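\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\bp}{\noindent\textit{Proof.} }
\newcommand{\ep}{\hfill$\Box$\medskip}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\begin{document}

\title{Classical diffeomorphism groups\\ do not act in lower dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
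We answer Ghys's question on homomorphisms of diffeomorphism groups for the simple groups of hamiltonian, exact volume-preserving, and contact diffeomorphisms of a manifold $M$. If such a group acts non-trivially by homeomorphisms on a topological manifold $N$, then $\dim N\ge\dim M$. No continuity is assumed. We show that every action is continuous and that the points of $N$ are equivariantly labelled by finite subsets of $M$. For closed $M$, connected $N$, and non-trivial $C^1$ actions, equality of dimensions makes $N$ a covering of $M$.

\bigskip\noindent
\textit{\textbf{MSC 2020:} Primary 57S05; Secondary 17B66, 22A05, 53D10, 58D05.}

\medskip\noindent
\textit{\textbf{Key words:} hamiltonian diffeomorphisms; volume-preserving diffeomorphisms; contactomorphisms; subalgebras of finite codimension; automatic continuity.}
\end{abstract}

\section{Introduction}

By a theorem of Filipkiewicz \cite{Fi}, a smooth manifold $M$ can be recovered from the abstract group $\Diff_c(M)_0$ of its diffeomorphisms compactly isotopic to the identity. This is the group counterpart of the theorem of Shanks and Pursell \cite{SP} on Lie algebras of vector fields. Isomorphisms of the groups preserving a volume form, a symplectic form, or a contact structure were described by Banyaga \cite{B2} and by Banyaga and McInerney \cite{BM}.

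General homomorphisms are harder, since these groups also act on products, coverings, and jet bundles. Ghys \cite{Gh} asked whether an embedding of the diffeomorphism group of $M$ into that of $N$ forces $\dim M\le\dim N$, and whether the action on a boundary can be extended to the interior. The first question was answered by Mann \cite{M1} for $\dim N=1$ and by Hurtado \cite{Hu} for all homomorphisms $\Diff_c(M)_0\to\Diff_c(N)_0$. The work closest to ours is that of Chen and Mann \cite{CM}, who classified the orbits of actions of the full groups of homeomorphisms and of $C^r$ diffeomorphisms, and answered the second question. For homeomorphism groups continuity is automatic \cite{RS,Ro,M2}. For diffeomorphism groups acting in lower regularity it is an assumption in \cite{CM}, where its removal is listed as open.

These theorems do not cover the three other classical groups, and we know of no answer to Ghys's questions for them in the literature. The proof in \cite{Hu} combines Militon's distortion theorem \cite{Mi} for the full group with estimates of derivatives on $N$. The proofs in \cite{Ro,M2} shrink balls by conjugations close to the identity, which cannot be done in the $C^\infty$ topology or in the presence of an invariant volume. Moreover, the corresponding Lie algebras of vector fields are not modules over the ring of functions.

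In this note we answer both questions for the hamiltonian, volume-preserving, and contact groups. The main result (Theorem \ref{main}) concerns an arbitrary homomorphism of such a group into the group of \emph{homeomorphisms} of a manifold $N$. It attaches to each point of $N$ a subset of $M$ with at most $\dim N/\dim M$ elements, which is empty only for fixed points.

The idea is taken from Grabowski's proof \cite{G2} that a local Lie algebra determines its base manifold, which continues \cite{Am,G1}. There one passes from a subalgebra $L$ of finite codimension to the space $U_L$ of elements whose brackets with everything lie in $L$. The differential character of the bracket then shows that $L$ is concentrated at finitely many points. We apply this to the isotropy algebra of a point of $N$. In order to have such an algebra we first prove that every action is continuous (Theorem \ref{cont}). The obstruction to continuity turns out to be a group generated by arbitrarily small normal subgroups indexed by open sets of $M$, and we show that a finite-dimensional manifold has no room for such a group.

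\section{Potentials and classical groups}

Throughout, $M$ is a connected smooth manifold without boundary, of dimension $m\ge2$, and $N$ is a topological manifold of dimension $q$, possibly with boundary. Both are second countable, and neither need be compact. A \emph{domain} is a non-empty connected open subset of $M$. In a group we write $[a,b]=aba^{-1}b^{-1}$.

\bigskip\noindent
\textbf{Definition 1.} A \emph{classical structure} on $M$ is one of the following. Each comes with a vector bundle $E$ and an \emph{anchor} $s\mapsto\wh s$ from sections of $E$ to vector fields.
\begin{description}
\item{(S)} A symplectic form $\omega$. Here $E=M\times\R$ and $i_{\wh s}\,\omega=ds$.
\item{(V)} A volume form $\mu$, with $m\ge3$. Here $E=\Lambda^{m-2}T^*M$ and $i_{\wh s}\,\mu=ds$.
\item{(C)} A cooriented contact distribution $\xi$. Here $E=TM/\xi$, and $\wh s$ is the unique contact vector field in the class $s$.
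\end{description}
A \emph{potential} is a compactly supported smooth section of $E$, required in case (S) to satisfy $\int s\,\omega^{m/2}=0$.

\bigskip
Let $\E$ be the space of potentials and $\E(K)$ the separable Fr\'echet space of those supported in a compact set $K$. Automorphisms of the structure act on $\E$ compatibly with the anchor. The Lie derivative defines a bracket $\{s,s'\}=\Lie_{\wh s}s'$. In cases (S) and (C) it is the Poisson or the Jacobi bracket. In case (V) it is not skew-symmetric, which will not matter.

Put $\cP(K)=C^\infty([0,1],\E(K))$, with the $C^r$ norms $\|\cdot\|_r$ on $[0,1]\times K$. For $u\in\cP(K)$ let $\varphi^u_t$ be the isotopy generated by $\wh{u_t}$, and let $e(u)=\varphi^u_1$. The product
$$(u*v)_t=u_t+(\varphi^u_t)_*v_t$$
makes $\cP(K)$ a connected Polish group with neutral element $0$, and $\varphi_t^{u*v}=\varphi_t^u\varphi_t^v$. If $\ol u$ denotes the inverse of $u$, then
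\begin{equation}\label{quot}
(\ol u*v)_t=(\varphi^u_t)^*(v_t-u_t).
\end{equation}
We regard $s\in\E(K)$ as a constant path and write $\exp s=e(s)$.

\bigskip\noindent
\textbf{Definition 2.} The \emph{classical group} of $M$ is $G=G(M)=\bigcup_Ke(\cP(K))$.

\bigskip
In case (S) this is the group of hamiltonian diffeomorphisms if $M$ is closed, and the kernel of the Calabi homomorphism otherwise. In case (V) it is the kernel of the flux. In case (C) it is the identity component of the group of compactly supported contactomorphisms. It acts transitively on $M$ and contains $G(O)$ for every domain $O$. The following is due to Banyaga \cite{B1} in case (S), to Thurston in case (V) (see \cite{B3}, Ch.~5), and to Rybicki \cite{Ry} in case (C).

\begin{theo}\label{simple}
The group $G(M)$ is simple. In particular, it is perfect and is generated by the elements $\exp s$, $s\in\E$.
\end{theo}

We need two routine lemmas. The first is the usual fragmentation (cf.\ \cite{B3}).

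\begin{lem}\label{frag}
Let a domain $O$ be the union of a family of open sets, and let $K\subset O$ be compact. There are compact sets $K_1,\dots,K_l$, each contained in a member of the family, such that every $u\in\cP(K)$ close to $0$ can be written as $u^1*\dots*u^l$ with $u^i\in\cP(K_i)$ and $u^i\to0$ as $u\to0$. Consequently, $G(O)$ is generated by the groups $e(\cP(K'))$ with $K'$ contained in members of the family.
\end{lem}

\bp There is a finite decomposition $s=\sum\pi_is$ of the elements of $\E(K)$, where each $\pi_i$ is a continuous linear map into the potentials supported in a fixed compact subset of a member. In cases (V) and (C) take $\pi_is=\rho_is$ for a partition of unity. In case (S) choose functions $\beta_i$ of integral $1$, compactly supported in the same members as the $\rho_i$, and write
$$s=\sum(\rho_is-c_i\beta_i)+\sum c_i(\beta_i-\beta_1),\qquad c_i=\int\rho_is\,\omega^{m/2}.$$
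Since $O$ is connected, each $\beta_i-\beta_1$ telescopes along a chain of overlapping members into a sum of potentials supported in single members.

Put $v^i=\pi_1u+\dots+\pi_iu$, $v^0=0$, and $u^i=\ol{v^{i-1}}*v^i$. By (\ref{quot}), $u^i$ is the pull-back of $\pi_iu$ by an isotopy which tends to the identity as $u\to0$. This gives the first assertion. The second follows because $\cP(K)$ is generated by any neighbourhood of $0$.
\ep

\begin{lem}\label{prod}
Let $u_{n,1},\dots,u_{n,k_n}\in\cP(K)$ satisfy $\sum_j\|u_{n,j}\|_r\to0$ for every $r$ as $n\to\infty$. Then $u_{n,1}*\dots*u_{n,k_n}\to0$.
\end{lem}

\bp The diffeomorphism $(t,x)\mapsto(t,\varphi^u_t(x))$ is the time-one map of the $\tau$-dependent vector field $t\,\wh{u_{\tau t}}$, whose $C^r$ norm is at most $C_r\|u\|_{r+1}$. By Gronwall's inequality, the isotopies of all the partial products, and their inverses, are therefore uniformly bounded in each $C^r$ norm. The whole product is the sum of the push-forwards of the $u_{n,j}$ by these isotopies.
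\ep

Next we make perfectness uniform near the identity. In case (S) a stronger statement was proved by Edtmair \cite{Ed}. The argument below deduces what we need from Theorem \ref{simple} alone.

\begin{prop}\label{perf}
There is an integer $c$ with the following property. Every compact neighbourhood $B$ of a point $x\in M$ contains a compact neighbourhood $B'$ of $x$ such that, for each neighbourhood $U$ of $0$ in $\cP(B)$ and all $u\in\cP(B')$ sufficiently close to $0$, the element $e(u)$ is a product of $c$ commutators of elements of $e(U)$.
\end{prop}

\bp Let $D_j$ be the closed ball of radius $j$ in $\R^m$ with its standard structure. Using a Darboux chart and a dilation, we can embed a neighbourhood of any $D_j$ in $B$, sending $0$ to $x$ and preserving the structure up to a constant factor. It thus suffices to treat $M=\R^m$ and to find one $j$ for which $B'=D_1$, $B=D_j$, $c=j$ have the required property.

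Consider sequences in $G$ under termwise multiplication, identifying those which eventually agree. The sequences $(e(u_n))$ with $u_n\to0$ in some $\cP(K)$ form a group $\cN$, normalized by the constant sequences. Put $\cC=G\,\cN$. We claim that
\begin{equation}\label{central}
\cN=[\cC,\cN].
\end{equation}
Fix $K$. For $p\in\cP(D_j)^{2j}$ put $w(p)=\prod_{i=1}^j[e(p_{2i-1}),e(p_{2i})]$, and let
$$R_j=\{(u,p)\in\cP(K)\times\cP(D_j)^{2j}: e(u)=w(p)\}.$$
These sets are closed, and their projections cover $\cP(K)$ since $G$ is perfect. So some $R_j$ has a non-meagre projection. By the Lindel\"of property it has a point $(u^\circ,p^\circ)$ all of whose neighbourhoods in $R_j$ have non-meagre projections. Apply Pettis' theorem (Theorem \ref{facts} (a) below) to these projections. If $u_n\to0$ in $\cP(K)$, we get $e(u_n)=w(p_n)w(p_n')^{-1}$ for large $n$, with tuples $p_n,p_n'\to p^\circ$. Modulo $[\cC,\cN]$ the group $\cN$ is central, so both $(w(p_n))$ and $(w(p'_n))$ are congruent to the constant $w(p^\circ)$. This proves (\ref{central}).

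Let $\cZ\subset\cN$ be the subgroup of sequences for which there is a $j$ such that, for every neighbourhood $U$ of $0$ in $\cP(D_j)$, almost all terms are products of $j$ commutators of elements of $e(U)$. The identities
$$[aa',v]=[a,a'va'^{-1}]\,[a',v],\qquad [a^{-1},v]=[a,a^{-1}va]^{-1}$$
show that $T=\{a\in\cC:[a,v]\in\cZ\text{ for all }v\in\cN\}$ is a group. It clearly contains $\cN$. It also contains every $a=\exp s$. Indeed, for $b=\exp(s/k)$ we have $a=b^k$ and
$$[a,v]=[\,b^k(vb)^{-k},\,vb\,].$$
Let $D_j$ contain the supports of $s$ and of the potentials defining $v$. Given $U$, choose $k$ with $s/k$ in the interior of $U$. Then almost all terms of both $vb$ and $b^k(vb)^{-k}$ lie in $e(U)$. Hence $T=\cC$ by Theorem \ref{simple}, and $\cZ=\cN$ by (\ref{central}).

Suppose now that no $j$ has the required property. Then for each $j$ there are a neighbourhood $U_j$ of $0$ in $\cP(D_j)$ and elements $u_{j,n}\in\cP(D_1)$, within distance $1/(j+n)$ of $0$, such that no $e(u_{j,n})$ is a product of $j$ commutators of elements of $e(U_j)$. Arranged in one sequence, the $e(u_{j,n})$ give an element of $\cN\setminus\cZ$, a contradiction.
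\ep

\section{Some facts about Polish groups}

With the compact-open topology, $\Homeo(N)$ is a Polish group. We use the following known results.

\begin{theo}\label{facts}\
\begin{description}
\item{(a)} If $A$ is a non-meagre analytic subset of a Polish group, then $AA^{-1}$ is a neighbourhood of the identity.
\item{(b)} A continuous surjective homomorphism of Polish groups is open.
\item{(c)} If the compact subsets of a metrizable group $Q$ have bounded dimension, then some neighbourhood of the identity in $Q$ contains no non-trivial arcwise connected subgroup.
\end{description}
\end{theo}

\bp Part (a) is Pettis' theorem (\cite{Ke}, 9.9 and 21.6), and (b) is a standard consequence of it. In (c), by the theorem of Gleason and Palais (\cite{GP}, \S7), the arc components of the open subsets of $Q$ form a base of a Lie group topology on $Q$. A Lie group has no small subgroups.
\ep

The next theorem uses the finite dimension of $N$ in an essential way. Its second step adapts a dimension count from \cite{CM}, \S2.

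\begin{theo}\label{small}
Let $\cS$ be a closed subgroup of $\Homeo(N)$. Suppose that closed normal subgroups $\cS(O)$ of $\cS$ are given for all domains $O\subset M$, increasing with $O$ and with $\cS(M)=\cS$, such that
\begin{description}
\item{(i)} $\cS(O)$ and $\cS(O')$ commute if $O\cap O'=\emptyset$;
\item{(ii)} if $O$ is a union of domains $O_i$, then the $\cS(O_i)$ generate a dense subgroup of $\cS(O)$;
\item{(iii)} for every neighbourhood $V$ of the identity, every point of $M$ lies in a domain $O$ with $\cS(O)\subset V$.
\end{description}
Then $\cS$ is trivial.
\end{theo}

\bp Let $\rho$ be a compatible left-invariant metric on $\cS$. The metric $d(g,h)=\rho(g,h)+\rho(g^{-1},h^{-1})$ is complete. If a normal subgroup lies in the $\rho$-ball of radius $\eps$ about $1$, then all its cosets have $d$-diameter at most $2\eps$.

\smallskip\noindent
\textit{Step 1. The arc component $P(O)$ of the identity in $\cS(O)$ is dense in $\cS(O)$.}

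Let $k\in\cS(O)$ and $\eps>0$. We construct words $w_0,w_1,\dots$, where $w_0$ is the single letter $k$. For $j\ge1$, each letter of $w_j$ will belong to a specified group $\cS(O')$, $O'\subset O$, whose cosets have diameter at most $2^{-j}$. To pass from $w_j$ to $w_{j+1}$, use (ii) and (iii) to replace each letter from $\cS(O')$ by a non-empty word whose letters come from sufficiently small subdomains of $O'$. Choose these approximations so close that the partial products of $w_j$ change by less than $2^{-j}\eps$.

Assign consecutive subintervals of $[0,1)$ to the letters, subdividing whenever a letter is replaced. Let $\gamma_j(t)$ be the product of the letters of $w_j$ preceding the one assigned to $t$, and let $\gamma_j(1)$ be the full product. For $j\ge1$, the jumps of the step function $\gamma_j$ are at most $2^{-j}$, and $d(\gamma_{j+1},\gamma_j)\le2^{-j}(1+\eps)$ everywhere. So the $\gamma_j$ converge uniformly to a continuous path in $\cS(O)$, which starts at $1$ and ends within $2\eps$ of $k$.

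\smallskip
Now fix $y\in N$. Call a domain $O$ \emph{good} if the commutator subgroup of $\cS(O)$ fixes $y$. Let $Z$ be the set of points of $M$ lying in no good domain.

\smallskip\noindent
\textit{Step 2. The set $Z$ is finite.}

Otherwise there are pairwise disjoint domains $O_1,O_2,\dots$ which are not good. The groups $P_i=P(O_i)$ commute with each other. For a set $I$ of $q+1$ indices and $i\in I$, consider the subgroup
$$A_i^I=\Big\{k\in P_i:\ kl\,y=y\text{ for some }l\in\prod_{j\in I\setminus\{i\}}P_j\Big\}.$$
We claim that $A_i^I$ is dense in $P_i$ for some $i\in I$. If not, choose paths $\gamma_i$ in $P_i$ starting at $1$ such that the functions $\theta_i(t)=\rho(\gamma_i(t)^{-1},A^I_i)$ satisfy $\theta_i(1)>0$. Define maps of the cube $[0,1]^I$ by
$$f(t)=\prod_{i\in I}\gamma_i(t_i)\,y\in N,\qquad \theta(t)=(\theta_i(t_i))_{i\in I}\in\R^{q+1}.$$
If $f(t)=f(t')$, then $\gamma_i(t_i)\in\gamma_i(t'_i)A_i^I$ for all $i$, so $\theta(t)=\theta(t')$. Thus $\theta$ factors continuously through the image of $f$, a compact set of dimension at most $q$. By \cite{HW}, Theorem VI.1, $\theta$ is then a uniform limit of continuous maps omitting the point $(\theta_i(1)/2)_{i\in I}$. Since $\theta_i(0)=0$, this contradicts the Poincar\'e--Miranda theorem and proves the claim.

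Colour each $I$ by the position, in increasing order, of an index $i$ provided by the claim. By Ramsey's theorem, all $(q+1)$-element subsets of some infinite set have the same colour. We can therefore find $I,J$ with $I\cap J=\{i\}$ such that both $A_i^I$ and $A_i^J$ are dense in $P_i$. For $k\in A_i^I$ and $k'\in A_i^J$, with corresponding $l$ and $l'$, the element $[k,k']=[kl,k'l']$ fixes $y$. By Step 1 the domain $O_i$ is good, a contradiction.

\smallskip\noindent
\textit{Step 3. The group $\cS$ fixes $y$.}

The set $M\setminus Z$ is a domain. Apply (ii) to the cover of $M$ by $M\setminus Z$ and small domains about the points of $Z$. By (iii) and normality, $V\cS(M\setminus Z)$ is dense in $\cS$ for every neighbourhood $V$ of $1$ in $\cS$. Hence $\cS=\cS(M\setminus Z)$.

Let $R$ be the closed subgroup generated by the commutator subgroups of the $\cS(O)$ with $O$ good. It is normal and fixes $y$. By paracompactness, $M\setminus Z$ has a cover by domains any two of which are either disjoint or contained in a common good domain. So $\cS/R$ is abelian by (i) and (ii), and the stabilizer $\cS_y\supset R$ is normal.

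The group $Q=\cS/\cS_y$ maps continuously and injectively into $N$, so its compact subsets have dimension at most $q$. By Theorem \ref{facts} (c) and (iii), every point of $M$ lies in a domain $O$ such that $P(O)$ has trivial image in $Q$. By Step 1 and (ii), $Q$ is trivial. As $y$ was arbitrary, $\cS$ is trivial.
\ep

\section{Continuity of actions}

The following lemma is a smooth version of the diagonal argument of Rosendal and Solecki \cite{RS} (see also \cite{Ro,M2}).

\begin{lem}\label{diag}
Let $W=W^{-1}\subset G$, and suppose that $G=\bigcup_{i\ge1}g_iW$. For every $x\in M$ there are a compact neighbourhood $B$ of $x$ and a neighbourhood $U$ of $0$ in $\cP(B)$ such that $[a,b]\in W^{10}$ for all $a,b\in e(U)$.
\end{lem}

\bp We first show that every domain $O$ contains a closed ball $B$, with a neighbourhood $U$ of $0$ in $\cP(B)$, such that each $a\in e(U)$ agrees on $B$ with an element of $W^2\cap G_O$. Here $G_O$ is the group of elements of $G$ equal to the identity outside $O$.

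Take disjoint closed balls $B_1,B_2,\dots$ in a compact set $K\subset O$, and let $U_i=\{u\in\cP(B_i):\|u\|_i<2^{-i}\}$. Suppose that for every $i$ there is $u_i\in U_i$ such that $e(u_i)$ agrees on $B_i$ with no element of $g_iW\cap G_O$. The series $\sum u_i$ converges in $\cP(K)$, and $e(\sum u_i)\in G_O$ agrees with $e(u_i)$ on $B_i$. So it lies in no $g_iW$, which is absurd. Hence there is an $i$ such that every $e(u)$, $u\in U_i$, agrees on $B_i$ with some $f_u\in g_iW\cap G_O$. The elements $f_0^{-1}f_u\in W^2\cap G_O$ are as required.

Apply this to $O$ to obtain $(B',U')$, and then to the interior of $B'$ to obtain $(B'',U'')$. For $a,b\in e(U'\cap U'')$ we get elements $aa',bb'\in W^2$, where $a'$ is the identity on $B'$, while $b'$ is the identity on $B''$ and outside $B'$. Thus $a'$ commutes with $a,b,b'$, and $b'$ commutes with $a,b$. It follows that $[a,b]=[aa',bb']\in W^8$.

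Finally, $M=\bigcup g_iWx$, so by Baire's theorem we may choose $O$ inside the closure of $Wx$. Take $w\in W$ with $wx$ in the interior of $B''$, and put $B=w^{-1}(B'')$, $U=w^*(U'\cap U'')$.
\ep

\begin{theo}\label{cont}
For every homomorphism $\Phi:G\to\Homeo(N)$ and every compact $K\subset M$, the map $\Phi\circ e$ is continuous on $\cP(K)$.
\end{theo}

\bp Let $\Gamma_K$ be the closure of the graph of $\Phi\circ e$ in $\cP(K)\times\Homeo(N)$. It is a Polish group, and its projection onto $\cP(K)$ is open by Theorem \ref{facts} (b). The kernel of this projection is the closed group
$$\cS_K=\{\lim\Phi(e(u_n)):\ u_n\to0\text{ in }\cP(K),\text{ and the limit exists}\},$$
the analogue of the separating space of a linear operator. If $\cS_K$ is trivial, then the projection is a homeomorphism and we are done. For a domain $O$, let $\cS(O)$ be the closure of $\bigcup_{K\subset O}\cS_K$. We check the hypotheses of Theorem \ref{small} for $\cS=\cS(M)$.

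Suppose that $v_n\to0$ in $\cP(K)$ with $K\subset O$, and that $u_n\to0$ in some $\cP(K')$. Then the paths $e(u_n)_*v_n$ tend to $0$, with supports eventually in a fixed compact subset of $O$. Hence $\cS(O)$ is normal in $\cS$. Similarly, $\Phi(g)\cS_K\Phi(g)^{-1}=\cS_{g(K)}$ for $g\in G$. Property (i) is clear.

For (iii) we may assume that $V$ is a closed neighbourhood of $1$ in $\Homeo(N)$. Choose a symmetric neighbourhood $V_0$ with $V_0^{10c}\subset V$, where $c$ comes from Proposition \ref{perf}. Since $\Phi(G)$ is separable, countably many left translates of $W=\Phi^{-1}(V_0)$ cover $G$. Take $B$ and $U$ from Lemma \ref{diag}, and then $B'$ from Proposition \ref{perf}. For $u\in\cP(B')$ close to $0$ we have $e(u)\in W^{10c}$. So $\cS_{B'}\subset V$, which gives (iii).

For (ii), let $h=\lim\Phi(e(u_n))\in\cS_K$ with $K\subset O$. By Lemma \ref{frag}, for large $n$ we have $e(u_n)=g_{n,1}\cdots g_{n,l}$, where $g_{n,i}=e(u_n^i)$ and $u_n^i\to0$ in $\cP(K_i)$. After relabelling, $K_i\subset O_i$. Since $\Gamma_{K_i}\to\cP(K_i)$ is open, there are $k_{n,i}\in\cS_{K_i}$ with $\Phi(g_{n,i})k_{n,i}\to1$. Therefore
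$$\Phi(e(u_n))\,k'_{n,1}\cdots k'_{n,l}=\prod_{i=1}^l\Phi(g_{n,i})k_{n,i}\longrightarrow1,$$
where $k'_{n,i}=\Phi(f_{n,i})^{-1}k_{n,i}\Phi(f_{n,i})$ and $f_{n,i}=g_{n,i+1}\cdots g_{n,l}$. For large $n$ we have $f_{n,i}^{-1}(K_i)\subset O_i$, so $k'_{n,i}\in\cS(O_i)$. The products $k'_{n,1}\cdots k'_{n,l}$ tend to $h^{-1}$, which proves (ii).

By Theorem \ref{small}, all the groups $\cS_K$ are trivial.
\ep

\section{Spectra of subalgebras}

\textbf{Definition 3.} A linear subspace $L\subset\E$ is a \emph{closed subalgebra} if $\{L,L\}\subset L$ and $L\cap\E(K)$ is closed for every $K$. Its \emph{spectrum} is
$$\Sp(L)=\{x\in M:\ \wh s(x)=0\text{ for all }s\in L\}.$$

The following is modelled on \cite{G2}, \S4, where the algebras of all sections of local Lie algebras are treated without any topology. Closedness allows us to replace the commutative algebra used there by distributions, and so to include case (V).

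\begin{theo}\label{spec}
If $L$ is a closed subalgebra of finite codimension $d$ in $\E$, then $m\,|\Sp(L)|\le d$. Moreover, for some $r$, $L$ contains every potential whose $r$-jet vanishes at all points of $\Sp(L)$.
\end{theo}

\bp For a finite set $Z\subset\Sp(L)$, the evaluation $\E\to\bigoplus_{x\in Z}T_xM$ is surjective and vanishes on $L$. This gives the inequality.

Let $\E^+$ be the space of all compactly supported smooth sections of $E$, which differs from $\E$ only in case (S). The linear functionals on $\E^+$ vanishing on $L$ form a finite-dimensional space $A$. They are distributions, since $L$ is closed and of finite codimension. Put
$$U_L=\{s\in L:\ \{s,\E\}\subset L\}.$$
This is the kernel of a linear map $L\to\operatorname{End}(\E/L)$, so it has finite codimension. For $s\in U_L$ we even have $\{s,\E^+\}\subset L$. Indeed, in case (S) any $s'\in\E^+$ can be normalized by adding a function constant near the support of $s$. Therefore
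\begin{equation}\label{inv}
\Lie_{\wh s}\,\lambda=0\qquad\text{for }s\in U_L,\ \lambda\in A,
\end{equation}
where $(\Lie_{\wh s}\,\lambda)(s')=-\lambda(\{s,s'\})$.

Since $G$ is transitive, the $1$-jets of the fields $\wh s$, $s\in\E$, form a vector bundle $J$ over $M$. The map $\E\to\bigoplus_{x\in Z}J_x$ is surjective for every finite $Z\subset M$. So the set $Z_0$ of points $x$ for which $U_L\to J_x$ is not surjective is finite. Near a point outside $Z_0$, every $s\in\E$ satisfies $j^1\wh s=\sum f_i\,j^1\wh{s_i}$ with smooth functions $f_i$ and $s_i\in U_L$. In local coordinates,
\begin{equation}\label{loc}
\Lie_X\lambda=\sum_aX^a\partial_a\lambda+b(j^1X)\lambda,
\end{equation}
where the matrix $b$ depends linearly and pointwise on $j^1X$. Thus $\Lie_{\wh s}\,\lambda=\sum f_i\Lie_{\wh{s_i}}\lambda$. By (\ref{inv}), on $M\setminus Z_0$ every $\lambda\in A$ is annihilated by all the fields $\wh s$, hence by all local infinitesimal automorphisms of the structure.

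In a Darboux chart these include the translations (the Heisenberg translations in case (C)), which preserve Lebesgue measure and the standard trivialization of $E$. So $\lambda$ has constant coefficients there. In case (V) the coefficients form an $\mathfrak{sl}_m$-invariant element of $\Lambda^{m-2}\R^m$, which is zero. In case (C) the contact dilations rescale $\lambda$ non-trivially, so again $\lambda=0$. In case (S), $\lambda$ is a constant multiple of the Liouville measure on the connected set $M\setminus Z_0$, and this measure vanishes on $\E$. In all cases, $L$ is the common kernel in $\E$ of the space $A_0$ of those $\lambda\in A$ which are supported in $Z_0$.

The elements of $A_0$ are combinations of derivatives of Dirac masses, of order at most some $r$. It remains to show that a point $x$ in the support of one of them belongs to $\Sp(L)$. Choose $\lambda\in A_0$ of the highest possible order at $x$, and let $s\in L$. Then $\Lie_{\wh s}\,\lambda\in A_0$, because $\{s,L\}\subset L$. If $\wh s(x)\ne0$, then by (\ref{loc}) this distribution has higher order at $x$ than $\lambda$. Hence $\wh s(x)=0$.
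\ep

\section{Homomorphisms}

Let $\Conf_k(M)$ be the manifold of $k$-element subsets of $M$. Given a homomorphism $\Phi:G\to\Homeo(N)$, we write $gy$ for $\Phi(g)(y)$.

\begin{theo}\label{main}
Let $M$ be a connected $m$-manifold with a classical structure, let $N$ be a topological $q$-manifold, and let $\Phi:G(M)\to\Homeo(N)$ be any homomorphism. Then to each $y\in N$ corresponds a finite set $F(y)\subset M$ such that:
\begin{description}
\item{(a)} $m\,|F(y)|\le q$, and $F(gy)=g(F(y))$ for all $g\in G(M)$.
\item{(b)} The group $G(M\setminus F(y))$ fixes $y$. For some $r=r(y)$, so does $\exp s$ whenever the $r$-jet of $s\in\E$ vanishes on $F(y)$.
\item{(c)} If $k\ge1$ and $N_k=\{y:|F(y)|=k\}$ is non-empty, then $F:N_k\to\Conf_k(M)$ is a locally trivial fibration. It is a covering if $km=q$.
\end{description}
\end{theo}

\begin{cor}
If $\dim N<\dim M$, then every homomorphism $G(M)\to\Homeo(N)$ is trivial. In particular, no group containing $G(M)$ embeds in $\Homeo(N)$. This applies to the groups of symplectic, volume-preserving, or contact transformations of $M$ of any class $C^r$, $0\le r\le\infty$.
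\end{cor}

\noindent\textit{Proof of Theorem \ref{main}.} For $y\in N$ put
$$L_y=\{s\in\E:\ \exp(ts)\,y=y\text{ for all }t\in\R\}.$$
Clearly $L_{gy}=g_*L_y$. Although the action is not differentiable, this set behaves like an isotropy algebra.

\begin{lem}\label{iso}
The set $L_y$ is a closed subalgebra of $\E$ of codimension at most $q$.
\end{lem}

\bp We first prove the following criterion.

\smallskip\noindent
$(*)$ \textit{If $u_n\to s\in\E(K)$ in $\cP(K)$, $0<\eps_n\to0$, and each $e(\eps_nu_n)$ fixes $y$, then $s\in L_y$.}

\smallskip\noindent
Put $a_n=\exp(\eps_ns)$. By (\ref{quot}), $e(\eps_nu_n)=a_n\,e(\eps_nv_n)$ with $v_n\to0$. For $t>0$ and $k_n=\lfloor t/\eps_n\rfloor$ we have
$$e(\eps_nu_n)^{k_n}=\exp(k_n\eps_ns)\prod_{j=k_n-1}^{0}e\big(\eps_n(a_n^j)^*v_n\big).$$
The $a_n^j$ lie in the compact family $\{\exp(\tau s):0\le\tau\le t\}$, so Lemma \ref{prod} applies to the product. By Theorem \ref{cont}, the image under $\Phi$ of the right-hand side tends to $\Phi(\exp ts)$, which therefore fixes $y$. This proves $(*)$.

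Let $s,s'\in L_y$. Applying $(*)$ to the paths $(\eps s*\eps s')_t=\eps(s+\exp(t\eps s)_*s')$, we get $s+s'\in L_y$. Thus $L_y$ is a linear subspace, and it is closed by Theorem \ref{cont}. It contains $\exp(ts)^*s'$ for all $t$, hence also the derivative $\{s,s'\}$ at $t=0$.

Suppose that $Y\subset\E$ is a subspace of dimension $q+1$ with $Y\cap L_y=0$. By invariance of domain, the continuous map $s\mapsto\exp(s)y$ is injective on no neighbourhood of $0$ in $Y$. So there are $s_n\ne s'_n$ in $Y$, tending to $0$, such that $e(\ol{s_n}*s'_n)$ fixes $y$. Put $\eps_n=|s_n'-s_n|$ for some norm on $Y$. Along a subsequence, $(s'_n-s_n)/\eps_n$ tends to a unit vector $s\in Y$. By (\ref{quot}), also $(\ol{s_n}*s'_n)/\eps_n\to s$. Then $s\in L_y$ by $(*)$, a contradiction.
\ep

Now put $F(y)=\Sp(L_y)$. Statement (a) and the second part of (b) follow from Lemma \ref{iso} and Theorem \ref{spec}. The first part of (b) follows too, since by Theorem \ref{simple} the group $G(M\setminus F(y))$ is generated by the $\exp s$ with $s$ supported in $M\setminus F(y)$.

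By (a) and (b), $F(y)$ meets a domain $O$ if and only if some element of $G(O)$ moves $y$. Hence the set
$$N(O)=\{y\in N:\ F(y)\cap O\ne\emptyset\}$$
is open, and so $F$ is continuous on $N_k$. Given $Z\in\Conf_k(M)$, choose $s_1,\dots,s_{km}\in\E$ whose anchors give a basis of $\bigoplus_{x\in Z}T_xM$. Each $Z'$ in a small open neighbourhood $\Omega$ of $Z$ equals $\sigma(Z')(Z)$, where $\sigma(Z')=\exp(\sum t_is_i)$ and the $t_i$ depend continuously on $Z'$. By Theorem \ref{cont}, the map
$$\Omega\times F^{-1}(Z)\to F^{-1}(\Omega),\qquad (Z',z)\mapsto\sigma(Z')z,$$
is a homeomorphism, with inverse $y\mapsto(F(y),\sigma(F(y))^{-1}y)$. If $km=q$, the image of each $\Omega\times\{z\}$ is open in $N$ by invariance of domain, so the fibre is discrete. This proves (c).
\ep

For differentiable actions fixed points can be excluded. We use the rescaling argument of Thurston's stability theorem \cite{T2}. The corresponding result for the full diffeomorphism groups is in \cite{CM}.

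\begin{theo}\label{bundle}
Let $M$ be closed, and let $G(M)$ act non-trivially by $C^1$ diffeomorphisms on a connected smooth manifold $N$. Then the action has no fixed point. Consequently, if $\dim N<2\dim M$, there is an equivariant locally trivial fibration $p:N\to M$, which is a covering if $\dim N=\dim M$.
\end{theo}

\bp If there is a fixed point, then some fixed point $y_0$ is a limit of non-fixed points $y_n$. Apply Theorem \ref{main} (b) to the linear action on $T_{y_0}N$. It shows that a basis is fixed by $G(M\setminus Z')$ for some finite $Z'$. By simplicity, the linear action is trivial.

Since $M$ is compact and $|F(y_n)|$ is bounded, we may assume that the sets $F(y_n)$ converge to a finite set $Z$. Choose $g_0\in G$ and a closed neighbourhood $B$ of $Z$ with $g_0(B)\cap B=\emptyset$. For large $n$ the group $H=\bigcup_{K\cap B=\emptyset}e(\cP(K))$ fixes $y_n$. By Lemma \ref{frag}, $H$ and $g_0Hg_0^{-1}$ generate $G$, so $g_0y_n\ne y_n$. In a chart about $y_0$ put, for $g\in G$ and large $n$,
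$$\tau_n(g)=\frac{gy_n-y_n}{|g_0y_n-y_n|}.$$
Every $\Phi(g)$ is $C^1$ with derivative the identity at $y_0$. By the mean value theorem, $\tau_n(gh)-\tau_n(g)-\tau_n(h)\to0$ whenever $\tau_n(h)$ is bounded. So the elements $h$ with $\tau_n(h)$ bounded form a subgroup. It contains $H$ and $g_0$, hence equals $G$. The limit of $\tau_n$ along a free ultrafilter is then a homomorphism $G\to\R^q$ which is non-zero on $g_0$. This contradicts perfectness.

If $q<2m$, it follows that $N=N_1$, and Theorem \ref{main} (c) applies.
\ep

\noindent\textbf{Remark.}

\smallskip\noindent
(a) The bound in Theorem \ref{main} (a) is attained by the diagonal action on $M^k$. Differentiability is needed in Theorem \ref{bundle}, as is shown by the action of $G(S^2)$ on the cone over $S^2$.

\smallskip\noindent
(b) The proofs apply without change to $\Diff_c(M)_0$, $m\ge2$. One takes $E=TM$ and $\wh s=s$, and Theorem \ref{simple} is then Thurston's theorem \cite{T1}.

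\begin{cor}\
\begin{description}
\item{(a)} Let $M_1,M_2$ be connected manifolds with classical structures of the same type, with $M_1$ closed and $\dim M_2\le\dim M_1$. For every non-trivial homomorphism $\Phi:G(M_1)\to G(M_2)$ there is a smooth covering $p:M_2\to M_1$ with $p\circ\Phi(g)=g\circ p$ for all $g$. It preserves the structure, up to a constant factor in cases (S) and (V).
\item{(b)} If $M$ is the boundary of a compact connected smooth manifold $W$, then the action of $G(M)$ on $M$ does not extend to an action on $W$ by $C^1$ diffeomorphisms.
\item{(c)} In the contact case, every action of $G(M)$ by homeomorphisms on a manifold of any dimension which preserves a finite Borel measure of full support is trivial.
\end{description}
\end{cor}

\bp (a) Theorem \ref{bundle} gives an equivariant topological covering $p$. The flows $\Phi(\exp ts)$ are continuous, hence smooth (\cite{MZ}, \S5.2). Let the anchors of $s_1,\dots,s_m$ span the tangent space at $p(y)$. The local inverse of $p$ through $y$ sends $g\,p(y)$ to $gy$, where $g=\exp(t_1s_1)\cdots\exp(t_ms_m)$, so it is smooth. Its rank is locally constant by equivariance. Being injective, it is an immersion. Thus $p$ is a local diffeomorphism.

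The structure of $M_2$, transported to an open set of $M_1$, is preserved by all the fields $\wh s$. The linear isotropy algebra preserves only the multiples of $\omega$ among $2$-forms in case (S), and only $\xi$ among hyperplanes in case (C). In case (V) proportionality is automatic. The factors are constant by transitivity.

(b) Since $m+1<2m$, an extension would give a continuous map $p:W\to M$ with $F(y)=\{p(y)\}$. For $x\in M$, the group $G(M\setminus\{p(x)\})$ fixes $x$, so $p(x)=x$. But a compact manifold does not retract onto its boundary.

(c) Cutting off the potential of a contact dilation, we see that every sufficiently small domain $O$ has infinitely many pairwise disjoint images $g_i(O)$, $g_i\in G$. The open sets $N(g_i(O))=g_iN(O)$ have equal measure, and each point of $N$ lies in at most $q/m$ of them. So they have measure zero and are empty. Hence $F(y)=\emptyset$ for all $y$.
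\ep

\end{document}
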